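\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sB}{\sigma_{\rm b}}
\newcommand{\sT}{\sigma_{\rm t}}
\newcommand{\sL}{\sigma_{\rm l}}
\newcommand{\sR}{\sigma_{\rm r}}
\DeclareMathOperator{\re}{Re}

\title{Free energy from the star-triangle relation:\\ a proof of the inversion relation method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
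This paper proves the analyticity assumption on which the inversion relation method rests. The result applies to non-degenerate, crossing-symmetric solutions of the star-triangle relation with a compact spin space, whose Boltzmann weights are positive, symmetric, and analytic in the spectral variable. For each such solution, the logarithm of the partition function of a $Z$-invariant lattice is the predicted sum over edges, up to an error of the order of the perimeter. This gives a proof of the Bazhanov-Sergeev formula for the free energy of the elliptic master solution, the quantum counterpart of $Q4$. The square lattice free energy is also proved for the non-compact models corresponding to $Q3_{(\delta=1)}$ and $Q3_{(\delta=0)}$, the second of which is the Faddeev-Volkov model. The proof is based on reflection positivity, and uses no Bethe ansatz.
\end{abstract}

\tableofcontents

\section{Introduction}

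This paper is concerned with the statistical mechanics of solutions of the star-triangle relation
\begin{equation}\label{STR}
\int d\nu(x_0)\prod_{i=1}^3W_{\eta-\theta_i}(x_i,x_0)
=R(\theta_1,\theta_2,\theta_3)\,W_{\theta_1}(x_2,x_3)\,W_{\theta_2}(x_1,x_3)\,W_{\theta_3}(x_1,x_2),
\end{equation}
where $\theta_1+\theta_2+\theta_3=\eta$. Continuous spin solutions of \eqref{STR} quantize the $Q$-type quad equations of Adler, Bobenko and Suris \cite{ABS,BS,BKS}. Kels \cite{Kels} extended this correspondence to the $H$-type equations, and raised the problem of determining the statistical properties of the associated models.

The first such property is the free energy. Baxter's $Z$-invariance \cite{Bax78} and the inversion relation method \cite{Str,Zam79,Bax82} predict that the partition function of a large lattice satisfies
\begin{equation}\label{prediction}
\log Z=\sum_{\text{edges }e}\log\kappa(\theta_e)+O(\text{perimeter}),
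\end{equation}
(see \cite[Section 2]{BKS}), where
\begin{equation}\label{inversion}
\kappa(\theta)\,\kappa(-\theta)=1,\qquad R(\theta_1,\theta_2,\theta_3)=\prod_{i=1}^3\frac{\kappa(\eta-\theta_i)}{\kappa(\theta_i)}.
\end{equation}
These equations do not determine $\kappa$. For example, a solution can be multiplied by $\exp(c\sin(\pi\theta/\eta))$. One solution is selected by \emph{assuming} that $\log\kappa$ is analytic and of moderate growth in a strip. Since a free energy is in general not even differentiable, this assumption carries the whole calculation. Baxter \cite{Bax03} describes the method as non-rigorous for this reason, and Bazhanov and Sergeev \cite[Section 2.2]{BS} ask for an independent derivation of the result for their master solution. The published free energies of the hyperbolic models \cite{BMS,Spi12} were obtained by the same method.

The rigorous results that I know of use additional structure. These include the Gaussian and Ising models on isoradial graphs \cite{Kenyon,BdTR}, which reduce to determinants, and the six-vertex model, where the Bethe roots can be controlled (see \cite{DKKMT} and its references). Here the analyticity assumption and \eqref{prediction} are deduced from \eqref{STR} and properties of a single Boltzmann weight.

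The argument is the following. Consider the correlation of two spins separated by two rapidity lines, with rapidities $t$ and $\eta-t'$. Reflection positivity shows that it is a positive semi-definite kernel in $(t,t')$. An entropy argument shows that it depends only on $t+t'$. It is therefore a Laplace transform, and so it is analytic and bounded in a strip. Differentiating \eqref{STR} transfers this property to $\kappa$. Uniqueness of the Gibbs state is not needed.

Several ingredients have precedents. Baxter and Enting \cite{BE} derived the Ising free energy from local correlations and the star-triangle relation. The dependence of correlations on rapidity differences is part of the picture in \cite{Bax78}, and their analyticity is suggested by the corner transfer matrix formulas of \cite{JMN}. Reflection positivity is used as in \cite{FILS}, and the passage from it to analyticity in a strip is familiar from \cite{KL}. For the use of entropy to compare a Gibbs measure with a Markov chain of rows, see \cite{GKS}.

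The paper is arranged as follows. Section \ref{sec:results} defines the models and states the results. The general theorem is proved in Sections \ref{sec:local} and \ref{sec:analytic}. Sections \ref{sec:ell} and \ref{sec:hyp} treat the elliptic and hyperbolic cases. The latter makes essential use of the asymmetric star-triangle relations of \cite{Kels}.

\section{Star-triangle relation and partition function}\label{sec:results}

\subsection{Boltzmann weights}

Spins take values in a compact metric space $X$, which carries a finite Borel measure $\nu$ of full support. Fix a crossing parameter $\eta>0$. A function of $\theta$ will be called \emph{regular} if it is odd and holomorphic in the strip $|\re\theta|<\eta$, is real for real $\theta$, and has a bounded derivative in each narrower strip. The following conditions are imposed on the Boltzmann weights.
\begin{itemize}
\item[(A1)] $\log W_\theta(x,y)=\sum_m c_m(\theta)\,g_m(x)\,g_m(y)$, where the $g_m:X\to[-1,1]$ are continuous, the $c_m$ are regular, and $\sum_m\sup_{|\re\theta|\le\eta'}|c_m'(\theta)|<\infty$ for each $\eta'<\eta$.
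\item[(A2)] Equation \eqref{STR} holds, with some spin independent factor $R$, for all $\theta_i>0$ with sum $\eta$.
\item[(A3)] For almost every $\theta\in(0,\eta)$, the operator on $L^2(\nu)$ with kernel $W_\theta$ is injective.
\end{itemize}
Thus $W_\theta$ is positive and symmetric for $0\le\theta<\eta$, and $W_0=1$. The factor $R$ is automatically positive, smooth and symmetric. When $X$ is finite, (A1) says only that $\log W_\theta(x,y)=\log W_\theta(y,x)$ is regular, and (A3) says that $\det W_\theta$ does not vanish identically. For example, the conditions hold for the Fateev-Zamolodchikov solution \cite{FZ},
\[
W_\theta(x,x+j)=\prod_{k=1}^{j}\frac{\sin(\pi(k-\frac12)/N-\theta)}{\sin(\pi(k-\frac12)/N+\theta)},\qquad X=\ZZ_N,\quad\eta=\frac{\pi}{2N},
\]
which tends to the identity matrix as $\theta\to\eta$.

\subsection{$Z$-invariant lattices}\label{sec:lattices}

A word $\bu=(u_1,\dots,u_n)$ of rapidities $u_j\in(0,\eta)$ defines an upward path in the plane, with steps $e^{\ii\pi u_j/\eta}$. If two consecutive letters are $v,u$ with $v>u$, a \emph{swap} replaces them by $u,v$. This moves one vertex of the path to the right, across a rhombus of \emph{type} $(u,v)$.

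A \emph{lattice} $\bu\to\bu'$ with $n$ rapidity lines is the union of the rhombi produced by a sequence of swaps from $\bu$ to $\bu'$. Its boundary consists of the first and last paths. Colour the vertices of each path alternately black and white. Spins are placed on the black vertices, and the edges are the black diagonals of the rhombi. In a rhombus of type $(u,v)$, the edge has $\theta_e=v-u$ if it joins the bottom and top vertices, and $\theta_e=\eta-v+u$ if it joins the left and right vertices. With the boundary spins fixed, the partition function is
\begin{equation}\label{Zdef}
Z=\int\prod_{e=(ij)}W_{\theta_e}(\sigma_i,\sigma_j)\prod_{i\ \text{interior}}d\nu(\sigma_i).
\end{equation}
These are Baxter's $Z$-invariant lattices in the physical regime. The parallelogram $v^ku^l\to u^lv^k$ is a piece of the square lattice with weights $W_\theta$ and $W_{\eta-\theta}$, where $\theta=v-u$.

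Two standard facts will be used. First, two lattices with the same $\bu$ and $\bu'$ are reduced words for the same permutation. They are therefore connected by braid moves \cite[Theorem 3.3.1]{BB}. A braid move exchanges the two tilings of a hexagon, and is an application of \eqref{STR}. Hence the two partition functions are equal if $R=1$. This is \emph{$Z$-invariance}.

Second, if the rapidities belong to a fixed finite set, then the vertex degrees and $|\log W_{\theta_e}|$ are bounded. Changing the boundary spins, or cutting along a path of length $n$, therefore changes $\log Z$ by $O(n)$. Consequently the square lattice has a free energy per site $F(\theta)=\lim(\log Z)/(\text{number of sites})$, which is independent of the boundary conditions. It is locally Lipschitz and satisfies $F(\theta)=F(\eta-\theta)$. Cutting a large parallelogram into copies of a $k\times l$ parallelogram shows that the latter has
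\begin{equation}\label{parallelogram}
\log Z=\tfrac12kl\,F(\theta)+O(k+l).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}. There is exactly one solution $\kappa$ of \eqref{inversion} for which $\log\kappa$ is regular. For each finite set $U\subset(0,\eta)$ there is a constant $C$ such that
\begin{equation}\label{main}
\Big|\log Z-\sum_e\log\kappa(\theta_e)\Big|\le Cn
\end{equation}
for every lattice with $n$ rapidity lines and rapidities in $U$, and all values of the boundary spins. In particular, $e^{F(\theta)}=\kappa(\theta)\,\kappa(\eta-\theta)$.
\end{theorem}

For the elliptic case, let the nomes $p,q$ be both real or complex conjugate, with $|p|,|q|<1$ and $pq=e^{-2\eta}>0$. Put
\[
\Gamma(z)=\prod_{j,k\ge0}\frac{1-p^{j+1}q^{k+1}/z}{1-p^jq^kz},\qquad(p;p)=\prod_{k\ge1}(1-p^k).
\]
The master solution \cite{BS} has $X=[0,\pi]$ and
\begin{equation}\label{master}
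W_\theta(x,y)=\Gamma(e^{\theta-\eta\pm\ii x\pm\ii y}),\qquad d\nu(x)=\frac{(p;p)(q;q)}{2\pi\,\Gamma(e^{\pm2\ii x})}\,dx,
\end{equation}
where a product is taken over all choices of signs.

\begin{theorem}\label{thm:ell}
For the master solution, \eqref{main} holds with
\begin{equation}\label{kappaell}
\log\kappa(\theta)=\sum_{m\ge1}\frac{a_m\sinh2m\theta}{m\cosh m\eta},\qquad a_m=\frac{e^{-m\eta}}{(1-p^m)(1-q^m)}.
\end{equation}
\end{theorem}

For the hyperbolic cases, let either $\bb>0$, or $|\bb|=1$ with $\re\bb>0$, and put $\eta=(\bb+\bb^{-1})/2$. In the convention of \cite{Kels},
\begin{equation}\label{HGF}
\log\Gamma_h(z)=\int_0^\infty\frac{dt}{t}\Big(\frac{\ii z}{t}-\frac{\sinh2\ii zt}{2\sinh(\bb t)\sinh(t/\bb)}\Big),\qquad\omega_\theta(x)=\frac{\Gamma_h(x+\ii\theta)}{\Gamma_h(x-\ii\theta)}.
\end{equation}
The two models, labelled by $\delta=0,1$, are
\begin{align}
W^{(0)}_\theta(x,y)&=\omega_\theta(x-y),& X&=\RR,& d\nu&=dx,\label{FV}\\
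W^{(1)}_\theta(x,y)&=\omega_\theta(x-y)\,\omega_\theta(x+y),& X&=[0,\infty),& d\nu&=4\sinh(2\pi\bb x)\sinh(2\pi x/\bb)\,dx.\label{GFV}
\end{align}
The weights \eqref{GFV} are even in each spin, and $\RR$ has been folded onto the half-line. For any of the models, the transfer matrix of a periodic row of $n\ge3$ sites of the square lattice is the operator
\begin{equation}\label{Tn}
T_n=D^{1/2}MD^{1/2}\quad\text{on }L^2(\nu^n),
\end{equation}
where $D$ is multiplication by $\prod_{j\in\ZZ_n}W_\theta(x_j,x_{j+1})$, and $M$ has kernel $\prod_jW_{\eta-\theta}(x_j,y_j)$.

\begin{theorem}\label{thm:hyp}
Let $0<\theta<\eta$, and define
\begin{equation}\label{kappahyp}
\log\kappa_h(\theta)=\int_0^\infty\Big(\frac{\sinh4\theta t}{4t\sinh(\bb t)\sinh(t/\bb)\cosh2\eta t}-\frac{\theta}{t^2}\Big)dt.
\end{equation}
For both \eqref{FV} and \eqref{GFV}, there is a constant $C$ such that
\begin{equation}\label{hypbound}
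1\le\frac{\|T_n\|}{\big(\kappa_h(\theta)\,\kappa_h(\eta-\theta)\big)^n}\le C\qquad\text{for all }n\ge3.
\end{equation}
Moreover, $\log Z=\sum_e\log\kappa_h(\theta_e)+o(k^2)$ for the $k\times k$ parallelogram, when the boundary spins are kept in a bounded set.
\end{theorem}

The continuous spin cases are collected in Table \ref{table}.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c}
Quad Equation & Boltzmann Weights & Partition Function per Edge & Lattice\\ \hline\hline
$Q4$ & \eqref{master} & \eqref{kappaell} & $Z$-invariant\\ \hline
$Q3_{(\delta=1)}$ & \eqref{GFV} & \eqref{kappahyp} & square\\ \hline
$Q3_{(\delta=0)}$ & \eqref{FV} & \eqref{kappahyp} & square
\end{tabular}
\caption{Continuous spin models for which the free energy is proved.}\label{table}
\end{table}

\section{Local distributions of spins}\label{sec:local}

\subsection{Lattices on a cylinder}

In this section spins are also placed on the white vertices, where they form a second copy of the model. A rhombus of type $(u,v)$, with bottom, right, top and left spins $\sB,\sR,\sT,\sL$, then has the weight
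\[
w_\theta(\sB,\sR,\sT,\sL)=W_\theta(\sB,\sT)\,W_{\eta-\theta}(\sL,\sR),\qquad\theta=v-u.
\]
Retiling a hexagon turns a star of one colour into a triangle, and a triangle of the other colour into a star, with the same parameters. The factors $R$ cancel. Thus both tilings have the same weight after the central spin is integrated out. This is the Yang-Baxter equation, and it also holds when one of the three rapidities is $0$.

Let $\cU^+$ be a finite multiset in $(0,\eta)$, and let $\cU=\cU^+\cup(\eta-\cU^+)$ have $2K\ge4$ elements. An ordering $\bu$ of $\cU$ is regarded as a closed path around a cylinder. Its spins are $s=(s_j)_{j\in\ZZ_{2K}}$, with the step $u_j$ leading from $s_{j-1}$ to $s_j$. A column of rhombi of types $(0,u_j)$ gives the kernel
\[
A_\bu(s,s')=\prod_jw_{u_j}(s_{j-1},s'_{j-1},s'_j,s_j).
\]
It is continuous and strictly positive. By Jentzsch's theorem \cite{Birkhoff}, it has positive left and right eigenfunctions $l_\bu$ and $r_\bu$, each unique up to a factor. After normalisation, these are the uniform limits of $1A_\bu^N$ and $A_\bu^N1$ as $N\to\infty$.

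Let $\bu\to\bu'$ be a swap of $u_j>u_{j+1}$. Let $B$ be the operator that acts on the $j$th spin with kernel $w_{u_j-u_{j+1}}(s_{j-1},s_j',s_{j+1},s_j)$. The Yang-Baxter equation reads $A_\bu B=BA_{\bu'}$. Since $B$ preserves positivity, uniqueness gives
\begin{equation}\label{exchange}
Br_{\bu'}\propto r_\bu,\qquad l_\bu B\propto l_{\bu'}.
\end{equation}
To a sequence of swaps $\bu\to\dots\to\bu'$, associate the probability measure with density proportional to
\begin{equation}\label{measure}
l_\bu(\text{first path})\,\Big(\prod_{\text{rhombi}}w\Big)\,r_{\bu'}(\text{last path}).
\end{equation}
By \eqref{exchange}, its marginal on any consecutive part of the sequence is the measure \eqref{measure} for that part.

\begin{lemma}\label{lem:type}
The law $P^{uv}_\cU$ of the four spins of a rhombus of type $(u,v)$ depends only on $u$, $v$ and $\cU$.
\end{lemma}

\begin{proof}
It is enough to consider a single swap, and by cyclic symmetry its position can be fixed. Take a second swap, involving two of the other letters. The two swaps can be made in either order, and both orders give the same measure \eqref{measure}. Hence the law of the first rhombus is the same before and after the second swap. Such exchanges connect all orderings of the other $2K-2$ letters.
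\end{proof}

For a real continuous function $g$ on $X$, and $u<v$, put
\begin{equation}\label{corr}
C_g(u,v)=C_g(v,u)=\int g(\sB)\,g(\sT)\,dP^{uv}_\cU.
\end{equation}
This is the correlation of the spins at the ends of any two consecutive steps $u,v$ of a path, in either order, because these steps form the left or right side of a rhombus of type $(u,v)$.

\begin{lemma}\label{lem:RP}
Let $t_1>\dots>t_k$ belong to $\cU^+$, with $t_i+t_j\ne\eta$ for all $i,j$. Then the matrix $\big(C_g(t_i,\eta-t_j)\big)_{i,j}$ is positive semi-definite.
\end{lemma}

\begin{proof}
Order $\cU^+$ as $t_1,\dots,t_K$, and start from the cyclic word $(t_1,\dots,t_K,\eta-t_K,\dots,\eta-t_1)$. In the first half, move $t_2$ to the front by swaps, then $t_3$, and so on up to $t_k$. Let $x_i$ be the spin at position $1$ while $t_i$ is the first letter. Make the mirror image swaps in the second half, and let $y_i$ be the mirror image of $x_i$, at position $-1$.

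Swaps in different halves commute. For any $i,j$ they can be interleaved so that one of the paths goes from $y_j$ to $x_i$ by the steps $\eta-t_j$, $t_i$. Therefore $\EE[g(x_i)g(y_j)]=C_g(t_i,\eta-t_j)$.

Now replace $l$ and $r$ in \eqref{measure} by $1A^N$ and $A^N1$. This gives a model on a finite cylinder, which is divided into two halves by the rows at positions $0$ and $K$. The halves have mirror image weights, because
\[
w_\theta(a,b,c,d)=w_\theta(c,b,a,d)=w_{\eta-\theta}(d,c,b,a).
\]
Given the spins in the two dividing rows, the vectors $(x_i)$ and $(y_i)$ are therefore independent and identically distributed. So $\EE[g(x_i)g(y_j)]$ is a Gram matrix. Let $N\to\infty$.
\end{proof}

\subsection{Infinite lattice limit}

The multisets $\cU^+$ are directed by inclusion, and each $P^{uv}_\cU$ is defined for all sufficiently large $\cU^+$. The set of probability measures on $X^4$ is weakly compact. By Tychonoff's theorem, the whole family has a cluster point $(P^{uv})_{0<u<v<\eta}$, which is now fixed. From here on $C_g$ is defined by \eqref{corr} with $P^{uv}$. Lemma \ref{lem:RP} then holds for arbitrary $t_i\in(0,\eta)$ with $t_i+t_j\neq\eta$.

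Put $J_\theta=\partial_\theta\log W_\theta$, and define the two edge energies
\[
E^{uv}=\int J_{v-u}(\sB,\sT)\,dP^{uv},\qquad\overline E^{uv}=\int J_{\eta-v+u}(\sL,\sR)\,dP^{uv}.
\]

\begin{prop}\label{prop:limit}
\begin{itemize}
\item[{\rm(i)}] Let $u_0,u_1<v_0,v_1$. Tile the plane by rhombi indexed by $(i,j)\in\ZZ^2$, of types $(u_i,v_j)$ with subscripts modulo $2$. There is a Gibbs measure, invariant under shifts of $i$ or $j$ by $2$, in which each rhombus has the law $P^{u_iv_j}$.
\item[{\rm(ii)}] If $F$ is differentiable at $\theta=v-u$, then $F'(\theta)=E^{uv}-\overline E^{uv}$.
\item[{\rm(iii)}] Let $u<v<y$, $\alpha=v-u$ and $\beta=y-v$, and write $\Sigma^{uv}=E^{uv}+\overline E^{uv}$. Then
\[
\partial_\alpha\log R(\alpha,\beta,\eta-\alpha-\beta)=\Sigma^{uy}-\Sigma^{uv},\qquad
\partial_\beta\log R(\alpha,\beta,\eta-\alpha-\beta)=\Sigma^{uy}-\Sigma^{vy}.
\]
\end{itemize}
\end{prop}

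\begin{proof}
(i) Given $k$, choose $\cU$ in which each of the four letters occurs at least $2k$ times, and for which the laws $P_\cU^{u_iv_j}$ are within $1/k$ of their limits, in a metric for weak convergence. Swap an alternating word of $2k$ letters $v_j$ past an alternating word of $2k$ letters $u_i$. Then \eqref{measure} gives a measure on a $2k\times2k$ block of the tiling, with the Gibbs conditional distributions at interior vertices. By Lemma \ref{lem:type}, each rhombus has the law $P_\cU^{u_iv_j}$. Average over the even shifts of the block, and take a weak limit as $k\to\infty$. The Gibbs property is preserved because the weights are continuous.

(ii) Take the same block with all rhombi of type $(u,v)$. Let $Z_\theta$ be its partition function for both colours, as a function of the boundary spins. Jensen's inequality for the conditional law of the interior spins gives
\[
\EE[\log Z_{\theta'}-\log Z_\theta]\ge(2k)^2\int\log(w_{\theta'}/w_\theta)\,dP^{uv}_\cU.
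\]
By \eqref{parallelogram}, $F(\theta')-F(\theta)\ge\int\log(w_{\theta'}/w_\theta)\,dP^{uv}$ for every $\theta'\in(0,\eta)$. Equality holds at $\theta'=\theta$, so the derivatives agree there.

(iii) Consider the hexagon $(y,v,u)\to(u,v,y)$. Under \eqref{measure}, its boundary spins have the same law for both tilings. Take the colour of the central vertex of the first tiling. In the rhombi of types $(u,v)$, $(v,y)$, $(u,y)$, the edges of this colour form a star with parameters $\eta-\alpha$, $\eta-\beta$, $\alpha+\beta$. In the second tiling they form a triangle with parameters $\alpha$, $\beta$, $\eta-\alpha-\beta$.

Differentiate the logarithm of \eqref{STR} with respect to $\alpha$. The left hand side becomes an expectation over the central spin, conditional on the boundary. Averaging over the boundary gives
\[
-\overline E^{uv}+E^{uy}=\partial_\alpha\log R+E^{uv}-\overline E^{uy}
\]
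for each $\cU$, and hence in the limit. The derivative in $\beta$ is treated in the same way.
\end{proof}

\section{Analyticity and the inversion relations}\label{sec:analytic}

\subsection{Difference property}

The cylinder has a preferred direction, so it is not evident that $C_g(u,v)$ depends only on $v-u$. This will follow from a general property of Gibbs measures.

Below, $H(\cdot\,|\,\cdot)$ denotes conditional differential entropy with respect to products of $\nu$. The variational principle \cite[Theorem 15.39]{Georgii} is used in the following form. For a periodic, bounded, nearest neighbour interaction, a periodic probability measure is Gibbs if and only if its entropy per site, plus its mean logarithmic weight per site, equals the free energy per site. For any periodic measure this sum is at most the free energy. (The periodic statement follows from the translation invariant one by grouping sites into blocks.)

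\begin{lemma}\label{lem:reflect}
Let all vertical edges of $\ZZ^2$ carry the same symmetric weight $V$, which is injective as a kernel on $L^2(\nu)$. Let the weight of the edge from $(x,k)$ to $(x+1,k)$ depend on its position only through the parity of $x+k$. Assume that all weights are continuous and positive. If $\mu$ is a Gibbs measure invariant under the shifts $(1,\pm1)$, then for each site $z$, the pairs $(\sigma_z,\sigma_{z+(0,1)})$ and $(\sigma_z,\sigma_{z-(0,1)})$ have the same law.
\end{lemma}

\begin{proof}
We may take $z$ in row $0$. Write $\rho_k$ for the configuration of the whole of row $k$. Let $\mu^+$ be the Markov chain of rows in which, for each even $k$, both $(\rho_k,\rho_{k+1})$ and $(\rho_k,\rho_{k-1})$ have the law of $(\rho_0,\rho_1)$ under $\mu$. Define $\mu^-$ in the same way from $(\rho_0,\rho_{-1})$. These measures are invariant under $(2\ZZ)^2$.

\emph{Step 1: $\mu^\pm$ are Gibbs measures.} The interaction is symmetric under reflection in any row, so $\mu^\pm$ and $\mu$ have the same mean logarithmic weight per site. Let $h$ be the free energy per site minus this quantity. Let $\Lambda_k=\{1,\dots,L\}\times\{k\}$ and $\Lambda=\Lambda_1\cup\dots\cup\Lambda_L$. The Gibbs property of $\mu$, the chain rule, and the fact that conditioning reduces entropy give
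\[
L^2h+O(L)=H_\mu(\sigma_\Lambda\,|\,\sigma_{\Lambda^c})\le\sum_{k=1}^LH_\mu(\sigma_{\Lambda_k}\,|\,\rho_{k-1}).
\]
The same holds with $\rho_{k+1}$ in place of $\rho_{k-1}$. By the invariance of $\mu$, any two terms of either sum agree up to a shift of $\Lambda_k$ by one site. Such a shift changes the entropy by $O(1)$, since the one-site conditional densities are bounded above and below. Thus $H_\mu(\sigma_{\Lambda_k}\,|\,\rho_{k\pm1})\ge Lh-O(1)$ for every $k$.

By the Markov property,
\[
H_{\mu^\pm}(\sigma_\Lambda)\ge\sum_{k=1}^LH_{\mu^\pm}(\sigma_{\Lambda_k}\,|\,\rho_j,\ j<k)=\sum_{k=1}^LH_{\mu^\pm}(\sigma_{\Lambda_k}\,|\,\rho_{k-1})\ge L^2h-O(L),
\]
because each term is one of the entropies just estimated. The variational principle now proves the claim.

\emph{Step 2: comparison.} For $t\in X$, put
\[
Y_\pm(\rho_0,t)=\EE_\mu\left[\frac{V(t,\sigma_{z\pm(0,1)})}{V(\sigma_z,\sigma_{z\pm(0,1)})}\,\Big|\,\rho_0\right]>0.
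\]
Let $\rho_0^t$ be $\rho_0$ with $\sigma_z$ replaced by $t$. Let $Y(\rho_0,t)$ be the factor by which this replacement multiplies the two horizontal weights at $z$. Under $\mu^\pm$, the rows $\rho_1$ and $\rho_{-1}$ are independent and identically distributed given $\rho_0$. The Gibbs property at $z$ therefore gives
\[
\EE\int\phi(\rho_0^t,\sigma_z)\,d\nu(t)=\EE\int\phi(\rho_0,t)\,Y(\rho_0,t)\,Y_\pm(\rho_0,t)^2\,d\nu(t)
\]
for every bounded measurable $\phi$. The expectations involve only the law of $\rho_0$, which is the same for $\mu^+$ and $\mu^-$. Hence $Y_+=Y_-$ almost everywhere.

Let $q_\pm(x,y)$ be the densities of $(\sigma_z,\sigma_{z\pm(0,1)})$ under $\mu$, which are bounded. Multiply $Y_+-Y_-$ by a bounded function $\psi(\sigma_z)$ and take the expectation. For almost every $t$,
\[
\int V(t,y)\left(\int\psi(x)\,\frac{q_+(x,y)-q_-(x,y)}{V(x,y)}\,d\nu(x)\right)d\nu(y)=0.
\]
By injectivity, the inner integral vanishes almost everywhere. As $\psi$ is arbitrary, $q_+=q_-$.
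\end{proof}

\begin{prop}\label{prop:difference}
If $W_\theta$ is injective, then $C_g(u,u+\theta)$ is independent of $u$.
\end{prop}

\begin{proof}
It suffices to compare two values $u_0,u_1$ with $|u_0-u_1|<\theta$. Put $v_1=u_0+\theta$ and $v_0=u_1+\theta$, and take the Gibbs measure of Proposition \ref{prop:limit}(i). Label the vertices so that the rhombus $(i,j)$ has bottom vertex $(i,j)$ and top vertex $(i+1,j+1)$. Restrict the measure to the vertices with $i+j$ odd, and give these the coordinates $x=(i-j-1)/2$ and $k=(i+j-1)/2$.

The vertical edges lie in rhombi of types $(u_0,v_1)$ and $(u_1,v_0)$, so all have the weight $W_\theta$. The horizontal edges have the weights $W_{\eta-v_0+u_0}$ and $W_{\eta-v_1+u_1}$, according to the parity of $x+k$. The measure is invariant under $(x,k)\to(x\pm1,k+1)$. At each site, the upward and downward edges have the two different types. Lemma \ref{lem:reflect} gives $C_g(u_0,v_1)=C_g(u_1,v_0)$.
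\end{proof}

\subsection{Analytic continuation}

The theorem of Bernstein and Widder \cite{Widder} states the following. Let $\Phi$ be continuous on $(0,2\eta)$, and let all matrices $(\Phi(t_i+t_j))$ with $t_i\in(0,\eta)$ be positive semi-definite. Then $\Phi(t)=\int_\RR e^{-t\xi}\,dm(\xi)$ for a positive measure $m$.

\begin{prop}\label{prop:analytic}
Let $|g|\le1$. There is an even holomorphic function $\widehat C_g$ on $|\re\theta|<\eta$, with $|\widehat C_g|\le1$, such that $C_g(u,u+\theta)=\widehat C_g(\theta)$ for almost every $\theta\in(0,\eta)$ and every $u$.
\end{prop}

\begin{proof}
Let $I\subset(0,2\eta)$ be the set of $t\neq\eta$ for which $W_{|\eta-t|}$ is injective. It has full measure by (A3). For $t\in I$, put $\Phi(t)=C_g(u,u+|\eta-t|)$, which is well defined by Proposition \ref{prop:difference}. By Lemma \ref{lem:RP}, the matrix $(\Phi(t_i+t_j))$ is positive semi-definite whenever all the sums $t_i+t_j$ lie in $I$. In particular $0\le\Phi\le1$, and
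\[
2\Phi(t)\le\Phi(t-s)+\Phi(t+s)\qquad\text{if }t,\ t\pm s\in I.
\]

For almost every pair $(t,t')$, all points of the progression $t+\ZZ(t'-t)$ in $(0,2\eta)$ belong to $I$. Along this progression $\Phi$ is a convex sequence with values in $[0,1]$. So on each compact subinterval, $|\Phi(t)-\Phi(t')|\le C|t-t'|$ for almost every pair. It follows that $\Phi$ agrees almost everywhere with a continuous function.

This continuous function satisfies the positivity condition for almost all choices of the $t_i$, hence for all, and so it is a Laplace transform. It therefore extends holomorphically to $0<\re t<2\eta$, with $|\Phi(t)|\le\Phi(\re t)\le1$. It also satisfies $\Phi(2\eta-t)=\Phi(t)$ by construction. Put $\widehat C_g(\theta)=\Phi(\eta-\theta)$.
\end{proof}

\subsection{Square lattice}

By (A1) and Proposition \ref{prop:analytic}, the function $E(\theta)=\sum_mc_m'(\theta)\,\widehat C_{g_m}(\theta)$ is even and holomorphic in $|\re\theta|<\eta$, and is bounded in each narrower strip. It equals $E^{u,u+\theta}$ for almost every $\theta\in(0,\eta)$ and every $u$. Thus $\chi(\theta)=\int_0^\theta E$ is regular.

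Put $f_0=e^{F-2\chi}$, which is locally Lipschitz on $(0,\eta)$. Proposition \ref{prop:limit}(ii) gives
\[
\Sigma^{u,u+\theta}=2E(\theta)-F'(\theta)=-(\log f_0)'(\theta)\qquad\text{for almost every }\theta.
\]
By Proposition \ref{prop:limit}(iii), the logarithms of $R(\alpha,\beta,\eta-\alpha-\beta)$ and $f_0(\alpha)f_0(\beta)/f_0(\alpha+\beta)$ have the same gradient almost everywhere. Hence there is a constant $a>0$ such that, for any real $\lambda$,
\[
R(\alpha,\beta,\eta-\alpha-\beta)=\frac{f(\alpha)f(\beta)}{f(\alpha+\beta)},\qquad f(\theta)=a\,e^{2\lambda\theta}f_0(\theta).
\]
The symmetry $R(\alpha,\beta,\gamma)=R(\gamma,\beta,\alpha)$ shows that $f(\theta)f(\eta-\theta)$ is constant. Choose $\lambda$ to make this constant $1$, so that $R=f(\theta_1)f(\theta_2)f(\theta_3)$.

Define $\log\kappa(\theta)=\chi(\theta)-\lambda\theta$, which is regular. Then $f=ae^F/\kappa^2$. Since $F(\theta)=F(\eta-\theta)$,
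\[
f(\theta)^2=\frac{f(\theta)}{f(\eta-\theta)}=\frac{\kappa(\eta-\theta)^2}{\kappa(\theta)^2}.
\]
This proves \eqref{inversion}, and also gives $ae^{F(\theta)}=\kappa(\theta)\kappa(\eta-\theta)$.

It remains to find $a$. The normalised weights $\cW_\theta=W_\theta/\kappa(\theta)$ satisfy \eqref{STR} with $R=1$, and their free energy is $-\log a$ for every $\theta$. As $\theta\to0$, $\cW_\theta\to1$ uniformly. In \eqref{STR}, take $\theta_1=\theta$, $\theta_2=\theta_3=(\eta-\theta)/2$ and $x_2=x_3$. With $\psi=\cW_{\eta/2}(\cdot,x_2)^2$, this gives
\[
\int\cW_{\eta-\theta}(x,y)\,\psi(y)\,d\nu(y)=(1+o(1))\,\psi(x)
\]
uniformly in $x$. So each chain of edges $\cW_{\eta-\theta}$ has free energy $o(1)$ per site, and the edges $\cW_\theta$ between the chains also contribute $o(1)$. Therefore $a=1$, and
\begin{equation}\label{Fformula}
e^{F(\theta)}=\kappa(\theta)\,\kappa(\eta-\theta).
\end{equation}

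For uniqueness, let $\Delta$ be the difference of two regular solutions $\log\kappa$, and put $d(\theta)=\Delta(\eta-\theta)-\Delta(\theta)$. Then $\sum_id(\theta_i)=0$ whenever $\sum_i\theta_i=\eta$, so $d$ is a multiple of $\theta-\eta/3$. Since $d(\eta/2)=0$, we have $d=0$. As $\Delta'$ is even, it follows that $\Delta'(\theta-\eta)=-\Delta'(\theta)$. Thus $\Delta'$ extends to a bounded antiperiodic entire function, which is zero by Liouville's theorem. Hence $\Delta=0$.

\subsection{General lattices}

To complete the proof of Theorem \ref{thm:main}, it must be shown that $\log Z=O(n)$ for the weights $\cW_\theta$. For these weights $Z$-invariance is exact. By \eqref{parallelogram} and \eqref{Fformula}, a $k\times l$ parallelogram has $\log Z=O(k+l)$. Constants below depend only on the weights and $U$, unless a subscript indicates otherwise.

Let $u$ be the smallest letter of a word $\bu$, and let $\bv=(v_1,\dots,v_k)$ be the word that remains when all letters $u$ are deleted. First consider the strip $\bv u^L\to u^L\bv$. Attach to one end a lattice that sorts $\bv$ into increasing order, move this lattice to the other end by $Z$-invariance, and remove it. This changes $\log Z$ by $O_\bv(1)$, and leaves a union of at most $|U|$ parallelograms. So the strip satisfies
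\begin{equation}\label{strip}
|\log Z|\le CL+O_\bv(1).
\end{equation}

Next take a Gibbs measure on the black vertices of the corresponding infinite strip, invariant under translation by two steps $u$. The vertices lie on $k+1$ parallel lines, numbered $j=0,\dots,k$. Order them first by $j$, and then by position along the line. Put
\[
\varphi(z)=H(\sigma_z\,|\,\sigma_y,\ y<z)+\tfrac12\sum_{e\ni z}\EE\log\cW_{\theta_e}.
\]
This is bounded, and has a constant value $\varphi_j$ on the line $j$. For a finite set $\Lambda$, the chain rule gives
\[
H(\sigma_\Lambda\,|\,\sigma_{\Lambda^c})\le\sum_{z\in\Lambda}H(\sigma_z\,|\,\sigma_y,\ y<z)\le H(\sigma_\Lambda).
\]
Add to each member the mean logarithmic weight of the edges in $\Lambda$. Up to boundary terms, the first member then equals $\log Z_\Lambda$ by the Gibbs property, and the last is at most $\log Z_\Lambda$ by Jensen's inequality. Therefore
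\begin{equation}\label{additive}
\log Z_\Lambda=\sum_{z\in\Lambda}\varphi(z)+O(|\partial\Lambda|).
\end{equation}
Apply \eqref{additive} to the strip for $(v_1,\dots,v_j)$, use \eqref{strip}, and let $L\to\infty$. This shows that the sums $\varphi_1+\dots+\varphi_j$ are bounded, uniformly in $j$ and $\bv$.

The lattice that moves all letters $u$ to the front of $\bu$ is a staircase region in the strip, with perimeter $O(n)$. Its $j$th row has $n_j$ rhombi, where $n_j$ counts the letters $u$ that follow $v_j$, so $n\ge n_1\ge\dots\ge n_k$. By \eqref{additive} and summation by parts, this lattice has
\[
\log Z=\tfrac12\sum_{j=1}^{k-1}n_{j+1}\varphi_j+O(n)=O(n).
\]
Repeat this with the next smallest letter, and so on. After at most $|U|$ stages the word is sorted, so every lattice that sorts a word has $\log Z=O(n)$. Finally, any lattice $\bu\to\bu'$, followed by a lattice that sorts $\bu'$, is a lattice that sorts $\bu$. Cutting along $\bu'$ proves \eqref{main}.\qed

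\section{Elliptic case}\label{sec:ell}

Theorem \ref{thm:ell} is proved by checking (A1)--(A3) for \eqref{master}, and identifying $\kappa$.

\subsection{Star-triangle relation}

The expansion
\begin{equation}\label{logGamma}
\log\Gamma(e^{z-\eta})=\sum_{m\ge1}\frac{2a_m\sinh mz}{m},\qquad|\re z|<\eta,
\end{equation}
follows from the product formula. It gives
\begin{equation}\label{logW}
\log W_\theta(x,y)=\sum_{m\ge1}c_m(\theta)\cos mx\cos my,\qquad c_m(\theta)=\frac{8a_m\sinh m\theta}{m}.
\end{equation}
Here $0<a_m\le Ce^{-m\eta}$, so (A1) holds. In terms of Jacobi theta functions, the density of $\nu$ is
\begin{equation}\label{density}
\frac{(pq)^{-1/8}}{2\pi}\,\vartheta_1(x;p^{1/2})\,\vartheta_1(x;q^{1/2}),
\end{equation}
and this is positive on $(0,\pi)$.

Spiridonov's elliptic beta integral \cite{Spi01} states that
\[
\int_0^\pi\prod_{j=1}^6\Gamma(t_je^{\pm\ii x})\,d\nu(x)=\prod_{j<k}\Gamma(t_jt_k)\qquad\text{if }|t_j|<1,\quad t_1\cdots t_6=pq.
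\]
As observed in \cite{BS}, the six values $e^{-\theta_i\pm\ii x_i}$ turn it into \eqref{STR}, with $R=\prod_i\Gamma(e^{-2\theta_i})$. This is (A2).

For $0<\theta<\eta$, all $c_m(\theta)$ are positive. The kernel \eqref{logW} is then positive semi-definite, and so are its pointwise powers. Expanding the exponential gives
\[
\langle\phi,W_\theta\phi\rangle\ge|\langle\phi,1\rangle|^2+\sum_{m\geq1}c_m(\theta)\,|\langle\phi,\cos mx\rangle|^2.
\]
The cosines are complete in $L^2(\nu)$, so $W_\theta$ is strictly positive definite. This proves (A3).

\subsection{Free energy}

The series \eqref{kappaell} is regular. By \eqref{logGamma} it satisfies
\[
\log\kappa(\eta-\theta)-\log\kappa(\theta)=\sum_{m\ge1}\frac{2a_m\sinh m(\eta-2\theta)}{m}=\log\Gamma(e^{-2\theta}).
\]
It therefore gives the unique solution in Theorem \ref{thm:main}, and Theorem \ref{thm:ell} follows.\qed

\section{Hyperbolic cases}\label{sec:hyp}

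The spin spaces are now non-compact, and the hyperbolic limit cannot simply be interchanged with the infinite lattice limit. Instead, the limit is taken for a row of fixed length, using bounds that are uniform in the nomes.

\subsection{Bounds for the transfer matrix}

\begin{lemma}\label{lem:bounds}
Consider a square lattice model with a compact spin space, and with continuous, positive, symmetric horizontal and vertical weights $W$ and $\overline W$. Let $F$ be its free energy per site. Then
\[
\|T_n\|\le(\sup W)\,\|\overline W\|\,e^{(n-1)F},
\]
where $\|\overline W\|$ is the operator norm. If $n$ is even, or $W$ is a positive semi-definite kernel, then also $\|T_n\|\ge e^{nF}$.
\end{lemma}

\begin{proof}
Let $T'_m$ be the column transfer matrix. The $n\times m$ torus has partition function $Z_{n,m}=\operatorname{Tr}T_n^m=\operatorname{Tr}(T'_m)^n$. As $m\to\infty$ through even values, $Z_{n,m}^{1/m}\to\|T_n\|$ and $\|T'_m\|^{1/m}\to e^F$. Under either additional hypothesis $Z_{n,m}\ge\|T'_m\|^n$, which gives the lower bound.

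For the upper bound, remove the $m$ horizontal edges between two adjacent columns. Let $\psi$ be the square root of the product of the vertical weights in one column. Then
\[
Z_{n,m}\le(\sup W)^m\langle\psi,(T'_m)^{n-1}\psi\rangle\le(\sup W)^m\,\|T'_m\|^{n-1}\operatorname{Tr}\overline W^m.
\]
Take $m$th roots and let $m\to\infty$.
\end{proof}

\subsection{Hyperbolic limit}

Define
\[
\gamma_\theta(t)=\frac{\sinh2\theta t}{t\sinh(\bb t)\sinh(t/\bb)},\qquad r_\theta(x)=\int_0^\infty\Big(\frac{2\theta}{t^2}-\gamma_\theta(t)\Big)\cos2xt\,dt.
\]
The function in brackets is even, and is holomorphic and $O(|t|^{-2})$ in a strip around $\RR$. So $r_\theta$ is continuous and decays exponentially. From \eqref{HGF},
\begin{equation}\label{omega}
\log\omega_\theta(x)=-2\pi\theta|x|-r_\theta(x).
\end{equation}
With $S(x)=(1-e^{-4\pi\bb x})(1-e^{-4\pi x/\bb})$, the model \eqref{GFV} takes the form
\begin{equation}\label{onewall}
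W^{(1)}_\theta(x,y)=e^{-2\pi\theta(x+y)}\,\omega_\theta(x-y)\,e^{-r_\theta(x+y)},\qquad d\nu=e^{4\pi\eta x}S(x)\,dx.
\end{equation}

In the elliptic model, take $p=e^{-\varepsilon\bb}$ and $q=e^{-\varepsilon/\bb}$, with $\varepsilon=\pi/\ell$. Measure the spins and spectral variables in units of $\varepsilon$, so that $X=[0,\ell]$ and $\eta=(\bb+\bb^{-1})/2$. Denote the normalised weights by $\cW^\ell_\theta$, and the measure by $\nu^\ell$.

\begin{prop}\label{prop:hyplimit}
Let $G(x)=2\varepsilon(x-\ell/2)^2$. As $\ell\to\infty$, uniformly for $x,y\in[0,\ell]$,
\begin{align*}
\cW^\ell_\theta(x,y)&=e^{\theta(G(x)+G(y))}\,\frac{\omega_\theta(x-y)}{\kappa_h(\theta)}\,e^{-r_\theta(x+y)-r_\theta(2\ell-x-y)}\,(1+o(1)),\\
d\nu^\ell(x)&=e^{-2\eta G(x)}\,S(x)\,S(\ell-x)\,(1+o(1))\,dx.
\end{align*}
\end{prop}

\begin{proof}
After rescaling, \eqref{logW} equals $L(|x-y|)+L(x+y)$, where
\[
L(s)=\frac\varepsilon2\sum_{m\ge1}\gamma_\theta(m\varepsilon/2)\cos m\varepsilon s.
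\]
The part $2\theta/t^2$ of $\gamma_\theta$ is summed using $\sum_m m^{-2}\cos m\phi=\pi^2/6-\pi\phi/2+\phi^2/4$, valid for $0\le\phi\le2\pi$. Poisson summation applies to the remainder. Uniformly for $0\le s\le2\ell$, this gives
\[
L(s)=\tfrac23\pi\theta\ell-2\pi\theta s+\varepsilon\theta s^2-\sum_{k\in\ZZ}r_\theta(s+2k\ell)+O(\varepsilon).
\]
In the same way, \eqref{kappaell} equals $\pi\theta\ell/3$ plus a Riemann sum for \eqref{kappahyp}. The first formula now follows from \eqref{omega} and
\[
G(x)+G(y)=2\varepsilon(x^2+y^2)-2\pi(x+y)+\pi\ell.
\]
For the second, Jacobi's imaginary transformation and triple product give
\[
\vartheta_1(\varepsilon x;e^{-\varepsilon\bb/2})=(2\ell/\bb)^{1/2}\,e^{-G(x)/\bb}\,(1-e^{-4\pi x/\bb})(1-e^{-4\pi(\ell-x)/\bb})\,(1+o(1)).
\]
Insert this, and the same formula with $\bb\to\bb^{-1}$, into \eqref{density}.
\end{proof}

Let $T_n^\ell$, $T_n^{(0)}$, $T_n^{(1)}$ be the transfer matrices \eqref{Tn} of the three models, with the weights divided by $\kappa$ or $\kappa_h$.

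\begin{prop}\label{prop:norms}
There is a constant $C$ such that $\|T_n^{(0)}\|\le C$ and $\|T_n^{(1)}\|\ge1$ for all $n\ge3$.
\end{prop}

\begin{proof}
For any function $G$, the gauge transformation
\[
W_\theta(x,y)\to e^{-\theta(G(x)+G(y))}\,W_\theta(x,y),\qquad d\nu\to e^{2\eta G}d\nu,
\]
replaces $T_n$ by a unitarily equivalent operator. Use it to remove the leading exponential factors in \eqref{onewall} and in Proposition \ref{prop:hyplimit}. All three models then have weights at most $Ce^{-c|x-y|}$, and bounded densities, uniformly for large $\ell$. The elliptic model has $F=0$ by Theorem \ref{thm:ell}, and its weights are positive definite. So Lemma \ref{lem:bounds} gives
\begin{equation}\label{ellbound}
1\le\|T_n^\ell\|\le C,
\end{equation}
with $C$ independent of $n$ and $\ell$.

Now fix $n$. Absorb the square roots of the densities into the kernels, so that the operators act on spaces with Lebesgue measure. For rows $x,y$, the kernels satisfy
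\[
T_n^{(1)}(x,y)=T_n^{(0)}(x,y)\,\Omega(x,y),\qquad
T_n^\ell(x,y)=T_n^{(0)}(x,y)\,\Omega(x,y)\,\Omega(\ell-x,\ell-y)\,(1+o(1)).
\]
Here $\Omega$ is bounded, and tends to $1$ when all $2n$ coordinates tend to infinity. The kernel $T_n^{(0)}$ is invariant under a common translation or reflection of the coordinates. It is at most $C_ne^{-c\,d(x,y)}$, where $d(x,y)$ is the diameter of the set of coordinates. Translating compactly supported test functions to the middle of $[0,\ell]^n$ gives $\|T_n^{(0)}\|\le\liminf_\ell\|T_n^\ell\|\le C$.

For the other inequality, choose functions $\xi_1,\xi_2$ of the first coordinate, with $\xi_1^2+\xi_2^2=1$ and derivatives $O(1/\ell)$, supported in $[0,2\ell/3]$ and $[\ell/3,\ell]$ respectively. Since
\[
1-\sum_i\xi_i(x)\xi_i(y)=\tfrac12\sum_i(\xi_i(x)-\xi_i(y))^2=O(d(x,y)^2/\ell^2),
\]
the Schur test gives $\|T_n^\ell-\sum_i\xi_iT_n^\ell\xi_i\|=o(1)$. On the support of $\xi_1$, either all coordinates are at most $5\ell/6$, or $d(x,y)\ge\ell/6$. In both cases the kernels $T_n^\ell$ and $T_n^{(1)}$ differ by $o(1)\,e^{-c\,d(x,y)/2}$. The same holds on the support of $\xi_2$, after the reflection $x\to\ell-x$. For a unit vector $\phi$, it follows that
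\[
\langle\phi,T_n^\ell\phi\rangle\le\|T_n^{(1)}\|\big(\|\xi_1\phi\|^2+\|\xi_2\phi\|^2\big)+o(1)=\|T_n^{(1)}\|+o(1).
\]
By \eqref{ellbound}, $\|T_n^{(1)}\|\ge1$.
\end{proof}

\subsection{Asymmetric star-triangle relations}

The factor $\Omega$ need not be at most $1$, so the endpoint $x=0$ could in principle bind the spins and increase the norm. This is excluded by the two star-triangle relations for $H3_{(\delta=1;\,\varepsilon=1)}$ in \cite[Sections 3.4 and 3.5]{Kels}, which connect the two hyperbolic models. Put
\[
V_\gamma(y,x)=\Gamma_h(y+x+\ii\gamma)\,\Gamma_h(y-x+\ii\gamma),\qquad\alpha=\tfrac12(\eta-\theta),\qquad\beta=\tfrac12(\eta+\theta).
\]
Let $R_\theta=\Gamma_h(\ii(\eta-2\theta))$, and let $\nu$ be as in \eqref{GFV}. For the spectral variables $\alpha,\theta$, the two relations read
\begin{align}
\int_0^\infty V_\beta(-y,x)\,V_\beta(y',x)\,W^{(1)}_{\eta-\theta}(x,x')\,d\nu(x)&=R_\theta\,V_\alpha(-y,x')\,V_\alpha(y',x')\,W^{(0)}_\theta(y,y'),\label{H3a}\\
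\int_\RR V_\beta(-y,x)\,V_\beta(y,x')\,W^{(0)}_{\eta-\theta}(y,y')\,dy&=R_\theta\,V_\alpha(-y',x)\,V_\alpha(y',x')\,W^{(1)}_\theta(x,x').\label{H3b}
\end{align}
They are the hyperbolic Askey-Wilson and Saalsch\"utz integrals, which hold in both regimes of $\bb$ \cite{Bult}.

\begin{prop}\label{prop:interface}
$\|T_n^{(1)}\|\le\|T_n^{(0)}\|$.
\end{prop}

\begin{proof}
Both operators have the same normalising factor, which is omitted in this proof. Let $D_\delta$, $M_\delta$ be the operators in \eqref{Tn} for the model $\delta$. Let $\cV_\gamma$ be the integral operator, with respect to $\nu^n$, with kernel
\[
\cV_\gamma(y,x)=\prod_{j\in\ZZ_n}V_\gamma(-y_{j-1},x_j)\,V_\gamma(y_j,x_j).
\]
We have $|V_\gamma(y,x)|^2=\omega_\gamma(y+x)\,\omega_\gamma(y-x)$, so \eqref{omega} gives
\begin{equation}\label{Vbound}
|V_\gamma(y,x)|\le Ce^{-2\pi\gamma\max(x,|y|)}.
\end{equation}
Thus $\cV_\gamma$ maps $\mathcal B_\gamma=L^1(e^{-4\pi\gamma\sum_jx_j}d\nu^n)$ to bounded continuous functions on $\RR^n$. Since $\alpha+\beta=\eta$ and $\beta-\alpha=\theta$, \eqref{onewall} shows that $M_1:\mathcal B_\alpha\to\mathcal B_\beta$ and $D_1:\mathcal B_\beta\to\mathcal B_\alpha$ are bounded. Also $M_0$ and $D_0$ are bounded in the supremum norm. All the integrals below therefore converge absolutely.

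Equations \eqref{H3a} and \eqref{H3b} give $\cV_\beta M_1=R_\theta^nD_0\cV_\alpha$ and $M_0\cV_\beta=R_\theta^n\cV_\alpha D_1$. Hence
\begin{equation}\label{intertwine}
\cV_\alpha(D_1M_1)^k=(M_0D_0)^k\,\cV_\alpha,\qquad k\ge1.
\end{equation}
Let $\phi\ge0$ be a bounded unit vector in $L^2(\nu^n)$ with compact support. Apply \eqref{intertwine} to $D_1^{1/2}\phi$, and evaluate at $y=0$.

Although $\cV_\alpha$ is complex, its value $\cV_\alpha(0,x)=\prod_j\omega_\alpha(x_j)^2$ is positive. So $\cV_\alpha(0,\cdot)D_1^{1/2}\ge c\phi$ for some $c>0$. For even $k$, the left hand side is then
\[
\big\langle\cV_\alpha(0,\cdot)D_1^{1/2},(T_n^{(1)})^k\phi\big\rangle\ge c\,\langle\phi,(T_n^{(1)})^k\phi\rangle\ge c\,\langle\phi,T_n^{(1)}\phi\rangle^k.
\]
On the right hand side, $(M_0D_0)^k=M_0D_0^{1/2}(T_n^{(0)})^{k-1}D_0^{1/2}$. By \eqref{omega} and \eqref{Vbound}, both $M_0(0,\cdot)$ and $\cV_\alpha D_1^{1/2}\phi$ belong to $L^2(\RR^n)$. So this side is at most $C_\phi\|T_n^{(0)}\|^{k-1}$. Letting $k\to\infty$ gives $\langle\phi,T_n^{(1)}\phi\rangle\le\|T_n^{(0)}\|$. The kernel of $T_n^{(1)}$ is positive and symmetric, so the supremum over such $\phi$ is its norm.
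\end{proof}

\subsection{Free energy}

Propositions \ref{prop:norms} and \ref{prop:interface} give $1\le\|T_n^{(1)}\|\le\|T_n^{(0)}\|\le C$, which is \eqref{hypbound}.

For fixed boundary spins, take either model with normalised weights, in the gauge used in Proposition \ref{prop:norms}. The gauge changes $\log Z$ only by a boundary term $O(k)$. Restrict the spins to $|x|\le K$, and let $F_K$, $T_{n,K}$, $Z_K$ refer to this compact model. Lemma \ref{lem:bounds} gives $e^{nF_K}\le\|T_{n,K}\|\le C$ for even $n$, so $F_K\le0$. It also gives $\|T_{n,K}\|\le Ce^{(n-1)F_K}$, with $C$ independent of $K$ and $n$. As $K\to\infty$, $\|T_{n,K}\|$ increases to $\|T_n\|\ge1$. Since $n$ is arbitrary, $F_K\to0$.

For the $k\times k$ parallelogram, \eqref{parallelogram} gives
\[
\log Z\ge\log Z_K=\tfrac12k^2F_K+O_K(k),
\]
and so $\liminf k^{-2}\log Z\ge0$. Conversely, tile the plane by copies of the parallelogram, adding one row and column if $k$ is odd, and confine the spins on the seams to $[0,1]$. By \eqref{omega}, moving one spin within a bounded set changes each logarithmic weight by a bounded amount, uniformly in the other spin. Hence $\log Z_K\le Ck$, because $F_K\le0$, and the constant is independent of $K\ge1$. Letting $K\to\infty$ gives $\log Z\le Ck$. This completes the proof of Theorem \ref{thm:hyp}.\qed

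\section{Conclusion}

For models satisfying (A1)--(A3), the analyticity of the free energy is a consequence of the analyticity of a single Boltzmann weight. The inversion relation method therefore gives the correct answer for all of them. This proves the free energy formulas proposed for the master solution \cite{BS} and, through the hyperbolic limit, for the Faddeev-Volkov model \cite{BMS} and its generalisation \cite{Spi12}. The asymmetric relations of \cite{Kels} also acquire a statistical meaning: they describe a movable interface between the two hyperbolic models.

Some cases are not covered. The hyperbolic result is proved only for the square lattice. The fishnet model \cite{Zam80}, which corresponds to $Q1_{(\delta=0)}$, has positive but unbounded weights, and needs a different control of the boundary conditions. The rational models have complex weights, and the chiral Potts model has neither symmetric weights nor the difference property.

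\end{document}
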